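\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\newtheorem{rem}[para]{\bf Remark}
\newtheorem{rems}[para]{\bf Remarks}
\theoremstyle{definition}
\newtheorem{dfn}[para]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}

\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ed}{ed}
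\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\Pf}{{\it Proof. }}

\begin{document}

\title[Ball quotients and accessory irrationalities]{Congruence Covers of Ball Quotients and Accessory Irrationalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the quotient $X$ of the complex $n$-ball by a congruence subgroup of the special unitary group of a hermitian form over a CM field, together with its covering of level $\fp$, where $\fp$ lies over a completely split good prime $p \ge 5$. We prove that this covering has essential dimension $n$ over every solvable extension of the function field of $X$. Thus no adjunction of radicals allows one to remove a single variable from the modular equation of level $\fp$, which answers the resolvent problem of Kronecker and Klein with radicals for these equations. We also show that the modular equation of genus $g$ and level $p$ needs at least $g-1$ variables after any solvable base change.
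\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\setcounter{subsection}{1}

This paper is about the finite morphisms of complex algebraic varieties
\[ Y = \Gamma(\fp)\backslash \B^n \longrightarrow X = \Gamma \backslash \B^n \;, \]
which are defined as follows. Let $F$ be a CM field, and let $V$ be a hermitian space over $F$ of dimension $h=n+1 \ge 2$, of signature $(n,1)$ at one archimedean place and positive definite at the others. The ball $\B^n$ is the space of negative lines at the first place. Fix an $\cO_F$-lattice $\Lambda \subseteq V$ on which the form is integral, and let $\Gamma_m \subseteq \SU(V)$ be the group of elements which preserve $\Lambda$ and act trivially on $\Lambda/m\Lambda$. The group $\Gamma$ is any group with $\Gamma_m \subseteq \Gamma \subseteq \Gamma_1$ for some $m \ge 1$. We call a prime number $p$ {\it good and split} if $p \nmid m$, if $\Lambda \otimes \Z_p$ is self-dual, and if $p$ splits completely in $F$. For a prime $\fp$ of $F$ above such a $p$, the group $\Gamma(\fp)$ is the kernel of the surjection $\Gamma \to \SL(\Lambda/\fp\Lambda) = \SL_h(\F_p)$. When $F$ is imaginary quadratic, $X$ is a Picard modular variety. In all other cases $X$ is compact.

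\vskip8pt

The resolvent problem asks to how few variables an algebraic function can be reduced. For a finite Galois extension $L|K$ of fields containing a field $k$, this number is the {\it essential dimension} $\ed_k(L|K)$ of Buhler and Reichstein \cite{BR}. It is the least transcendence degree over $k$ of a subfield $k \subseteq E \subseteq L$ which is stable under $\Gal(L|K)$ and on which this group acts faithfully. In the classical form of the problem one may first pass to an auxiliary extension $K'|K$, called an {\it accessory irrationality}, and the basic case is that in which $K'$ is obtained by extracting roots. This can change the answer. The general quintic needs two variables, by a theorem of Kronecker, and Klein reduced it to one variable by adjoining square roots.

\vskip8pt

Farb, Kisin and Wolfson \cite{FKW2} have formulated the problem for modular functions and for an arbitrary class of accessory irrationalities. For the class of extensions of degree prime to $p$, many congruence covers are known to be incompressible, cf. \cite{FKW1,BF,FS,FKW3}. These results say nothing once $p$-th roots are allowed, and we know of no lower bound in the literature, other than the trivial bound one, for a congruence cover over an arbitrary solvable extension. For the coverings above we determine the exact value.

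\begin{thm}\label{result1}
Let $p \ge 5$ be good and split, and put $K = \C(X)$ and $L = \C(Y)$. For every finite solvable Galois extension $K'|K$ one has
\[ \ed_\C(LK'|K') = n = \dim X \;. \]
\end{thm}

The proof admits many more accessory irrationalities than radicals. We say that a finite group {\it involves} a group $S$ if $S$ is isomorphic to a quotient of one of its subgroups. Denote by $\cA_{g,N}$ the moduli space of principally polarized complex abelian varieties of dimension $g$ with symplectic level-$N$ structure.

\begin{thm}\label{result2}
Let $p$ be a prime and let $j \ge 2$ be an integer, with $j \ge 3$ if $p \le 3$. In both statements below, $K'|K$ is a finite Galois extension whose group does not involve $\PSL_j(\F_p)$.

\vskip5pt

{\rm (i)} Suppose that $p$ is good and split and that $j \le n+1$. For $K = \C(X)$ and $L = \C(Y)$ one has $\ed_\C(LK'|K') \ge n+2-j$.

\vskip5pt

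{\rm (ii)} Suppose that $j \le g$. For $K = \C(\cA_{g,1})$ and $L = \C(\cA_{g,p})$ one has $\ed_\C(LK'|K') \ge g+1-j$.
\end{thm}

Theorem \ref{result1} follows from (i) with $j=2$. Its conclusion therefore remains true if, besides radicals, one adjoins roots of any equations of degree less than $p$, in any order and any number of times. On the way we obtain a similar exact result for the general additive polynomial in characteristic $p$, cf. \ref{additive}.

\vskip8pt

Here is an outline of the argument. The $p$-adic integral model of $Y$ has a point whose completed local ring is the Lubin-Tate deformation ring with Drinfeld level-one structure. Blowing up this point leads to the projective space ${\mathbb P}^{h-1}$ over $\Fpb$ with its action of $\SL_h(\F_p)$. Along a rational hyperplane this action has wild inertia group $\F_p^{h-1}$, and $\SL_{h-1}(\F_p)$ acts on the residue field. Radicals can absorb all tame ramification. They cannot absorb this wild ramification, because the group $\F_p^{h-1} \rtimes \SL_{h-1}(\F_p)$ is perfect. Hence the valuation of the hyperplane is non-trivial on every compression, and passing to residue fields lowers both $h$ and the dimension of the compression. One then repeats this step.

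\vskip8pt

Our results give no lower bound for the resolvent degree \cite{FW}, where the Galois groups of the accessory irrationalities are unrestricted. We do not treat inert primes, and we do not know the exact value in the Siegel case, where the dimension is $g(g+1)/2$.

\begin{rem}
Bounding essential dimension by induction along a valuation with non-trivial inertia goes back to \cite{BR}, where the inertia is central and tame. Reduction to characteristic $p$ is used for lower bounds in \cite{BRV} and \cite{FKW1}, and the specialization of towers of accessory irrationalities is studied in \cite{Rei}. Accessory irrationalities of bounded degree are the subject of \cite{Shukla}. The blow-up of the Lubin-Tate space of level one appears in Yoshida's work \cite{Yoshida}. The inertia and decomposition groups which we use in section \ref{sec:proj} are the linear counterparts of those computed on Lubin-Tate spaces, at a prime generated by a member of the Drinfeld basis, in \cite{Strauch2} and \cite[sec. 2]{CS}.
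\end{rem}

\section{Accessory extensions and the invariant $\delta$}

Throughout this section $q$ is a power of a prime $p$, and $j \ge 2$ is an integer with $(j,q) \neq (2,2),(2,3)$. We put
\[ S = \PSL_j(\F_q) \qquad \mbox{and} \qquad G_h = \SL_h(\F_q) \;\; \mbox{ for } h \ge j \;. \]
The group $G_h$ is perfect, its proper normal subgroups are central, and its quotient $\PSL_h(\F_q)$ is a non-abelian simple group which involves $S$.

\subsection{Preliminaries on groups and valuations}

\begin{para}{\it $S$-free groups.}
A profinite group will be called {\it $S$-free} if none of its finite continuous quotients involves $S$. This property passes to closed subgroups and to quotients. Because $S$ is simple, it also passes to extensions. Prosolvable groups and groups of order prime to $p$ are $S$-free.

We call a finite group $D$ {\it admissible} if it is perfect and has a solvable normal subgroup with quotient $\PSL_i(\F_q)$ for some $i \ge j$. The groups $G_h$ are admissible.
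\end{para}

\begin{lemma}\label{groups}
Let $D$ be admissible and let $\Delta$ be an $S$-free profinite group.

\vskip5pt

{\rm (i)} Every homomorphism $D \to \Delta$ is trivial.

\vskip5pt

{\rm (ii)} Suppose that $\Delta$ acts transitively and with closed stabilizers on a set $\Sigma$. Then every action of $D$ on $\Sigma$ which commutes with $\Delta$ is trivial.
\end{lemma}

\Pf (i) We may assume that $\Delta$ is finite. If the image of $D$ is non-trivial, it has a simple quotient $T$, which is non-abelian because $D$ is perfect. Every solvable normal subgroup of $D$ maps trivially to $T$. Hence $T \simeq \PSL_i(\F_q)$ with $i \ge j$, and $\Delta$ involves $S$, a contradiction.

\vskip8pt

(ii) Write $\Sigma = \Delta/\Delta_0$. The group of permutations of $\Sigma$ which commute with $\Delta$ is isomorphic to $N_\Delta(\Delta_0)/\Delta_0$. This is an $S$-free profinite group, so (i) applies. \qed

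\begin{para}\label{valuations}{\it Valuations.}
Valuations may have any rank, and are identified with their valuation rings. The residue field of a valued field $E$ is denoted by $\ol{E}$, and subfields carry the restricted valuation. We use the following standard facts, cf. \cite[ch. V, \S 2, and ch. VI, \S\S 8, 10]{Bourbaki} and \cite[ch. VI, \S 12]{ZS}.

\vskip5pt

(V1) For valued fields $k \subseteq E$ one has $\trdeg(\ol{E}|\ol{k}) \le \trdeg(E|k)$. The inequality is strict if the right side is finite and the valuation is trivial on $k$ but not on $E$.

\vskip5pt

(V2) Let $M|L$ be a normal algebraic extension, not necessarily finite or separable, and let $v$ be a valuation of $L$. Then $\Aut(M|L)$ acts transitively on the extensions of $v$ to $M$. For each extension $w$ the residue extension $\ol{M}|\ol{L}$ is normal, and the stabilizer of $w$ is a closed subgroup which maps continuously onto $\Aut(\ol{M}|\ol{L})$.

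\vskip5pt

(V3) If a finite group acts faithfully on a field $E$ and fixes a valuation, then the kernel of its action on $\ol{E}$, i.e., the inertia group, is solvable.
\end{para}

\subsection{Definition and properties of $\delta$}

By a {\it $D$-field} we mean a field on which the group $D$ acts by automorphisms. The action need not be faithful.

\begin{dfn}
An extension of $D$-fields $L \subseteq M$ is {\it elementary} if it is algebraic and normal, and if $\Aut(M|L)$ is $S$-free and commutes with the action of $D$. It is {\it accessory} if it is a finite tower of elementary extensions.
\end{dfn}

\begin{dfn}
Let $G = G_h$ with $h \ge j$, let $L$ be a $G$-field, and let $k$ be a subfield of $L^G$. We put
\[ \delta(L|k) = \inf \, \trdeg(E|k) \;, \]
where $E$ runs over the $G$-stable subfields of accessory extensions of $L$ which contain $k$ and on which $G$ acts non-trivially. If there is no such $E$, we put $\delta(L|k) = \infty$.
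\end{dfn}

It is immediate from the definition that $\delta(M|k) \ge \delta(L|k)$ when $M$ is accessory over $L$. The next statement relates $\delta$ to the resolvent problem.

\begin{prop}\label{basechange}
Let $L|K$ be a finite Galois extension, and let $G = G_h$ act on $L$ by $K$-automorphisms. Let $K'|K$ be a Galois extension, possibly infinite, with $S$-free Galois group.

\vskip5pt

{\rm (i)} The action of $G$ extends to an action on $LK'$ which is trivial on $K'$, and $L \subseteq LK'$ is then an elementary extension.

\vskip5pt

{\rm (ii)} If $G$ acts non-trivially on $L$, then $\ed_k(LK'|K') \ge \delta(L|k)$ for every subfield $k \subseteq K$.
\end{prop}

\Pf (i) The group $\Gal(LK'|K)$ is the fiber product of $\Gal(L|K)$ and $\Gal(K'|K)$ over $\Gal(L \cap K'|K)$. The last group is $S$-free, so $G$ maps trivially to it by \ref{groups} (i). We may therefore let $g \in G$ act as $(g,1)$. The group $\Gal(LK'|L)$ consists of elements of the form $(1,\sigma)$. It is thus $S$-free and commutes with $G$.

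\vskip8pt

(ii) The image of $G$ in $\Gal(LK'|K')$ is non-trivial. So $G$ acts non-trivially on every stable subfield of $LK'$ on which $\Gal(LK'|K')$ acts faithfully. \qed

\vskip8pt

The following lemma is the reason why certain ramification survives in accessory extensions.

\begin{lemma}\label{key}
Let $D$ be admissible, and let $L \subseteq M$ be an accessory extension of $D$-fields. Let $v$ be a $D$-invariant valuation of $L$, and let $w$ be any extension of $v$ to $M$.

\vskip5pt

{\rm (i)} The valuation $w$ is $D$-invariant.

\vskip5pt

{\rm (ii)} The extension of $D$-fields $\ol{L} \subseteq \ol{M}$ is accessory.

\vskip5pt

{\rm (iii)} Let $N$ be a normal subgroup of $D$ with $[D,N]=N$. If $N$ acts trivially on $\ol{L}$, then it acts trivially on $\ol{M}$.
\end{lemma}

\Pf By induction on the length of the tower we may assume that $M|L$ is elementary. Put $\Delta = \Aut(M|L)$.

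\vskip8pt

(i) The group $D$ permutes the extensions of $v$ to $M$, and this action commutes with that of $\Delta$. By (V2) and \ref{groups} (ii) it is trivial.

\vskip8pt

(ii) By (V2) the extension $\ol{M}|\ol{L}$ is normal, and $\Aut(\ol{M}|\ol{L})$ is a quotient of a closed subgroup of $\Delta$. Hence it is $S$-free and commutes with $D$.

\vskip8pt

(iii) An element of $N$ acts on $\ol{M}$ as an element of $\Aut(\ol{M}|\ol{L})$, and therefore commutes with the action of $D$ by the proof of (ii). Thus $[D,N] = N$ acts trivially on $\ol{M}$. \qed

\begin{prop}\label{properties}
Let $G = G_h$, let $L$ be a $G$-field, and let $k \subseteq L^G$.

\vskip5pt

{\rm (i)} For every extension of $G$-fields $L \subseteq L'$ one has $\delta(L|k) \ge \delta(L'|k)$.

\vskip5pt

{\rm (ii)} For every $G$-invariant valuation of $L$ one has $\delta(L|k) \ge \delta(\ol{L}|\ol{k})$.
\end{prop}

\Pf (i) It suffices to show that every accessory extension $M$ of $L$ embeds, equivariantly and over $L$, into an accessory extension of $L'$. By induction we may assume that $M|L$ is elementary, with group $\Delta$. Let $G$ act diagonally on $M \otimes_L L'$, and let $\Delta$ act on the first factor. These actions commute. As $M|L$ is normal, $\Delta$ acts transitively, with closed stabilizers, on the prime ideals of $M \otimes_L L'$, all of which are maximal. By \ref{groups} (ii) each of them is $G$-stable. The quotient by one of them is a $G$-field $M' = ML'$ which is normal over $L'$. Restriction identifies $\Aut(M'|L')$ with a closed subgroup of $\Delta$. Its elements commute with $G$, as they do so on $M$ and on $L'$. Hence $M'|L'$ is elementary.

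\vskip8pt

(ii) Let $M$ be accessory over $L$, and let $k \subseteq E \subseteq M$ be a stable subfield with non-trivial action. Extend the valuation to $M$. By \ref{key} the extension is $G$-invariant and $\ol{M}$ is accessory over $\ol{L}$. The kernel of the action of $G$ on $E$ is central. By (V3) the kernel of its action on $\ol{E}$ is therefore solvable, so $G$ acts non-trivially on $\ol{E}$. Using (V1) we obtain
\[ \delta(\ol{L}|\ol{k}) \le \trdeg(\ol{E}|\ol{k}) \le \trdeg(E|k) \;. \]
Now take the infimum over $E$. \qed

\begin{cor}\label{points}
Let $Z$ be a smooth connected quasi-projective variety over a field $k$ with a free action of $G = G_h$. Let $\Omega$ be a $G$-field with $k \subseteq \Omega^G$. If there is a $G$-equivariant $k$-morphism $\Spec \Omega \to Z$, then $\delta(k(Z)|k) \ge \delta(\Omega|k)$.
\end{cor}

\Pf The image $z \in Z$ is fixed by $G$ as a point of the scheme $Z$, and $k(z) \subseteq \Omega$ is an extension of $G$-fields. Because $Z \to Z/G$ is \'etale, the local ring $\cO_{Z,z}$ has a regular system of parameters $t_1, \ldots, t_r$ which consists of $G$-invariant elements. For $1 \le i \le r$ consider the $t_i$-adic valuation on the fraction field of $\cO_{Z,z}/(t_1, \ldots, t_{i-1})$. The composite of these valuations is a $G$-invariant valuation of $k(Z)$ which is trivial on $k$ and has residue field $k(z)$. By \ref{properties} we have $\delta(k(Z)|k) \ge \delta(k(z)|k) \ge \delta(\Omega|k)$. \qed

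\section{Projective spaces and deformations with level structures}

\subsection{Projective spaces in characteristic $p$}\label{sec:proj}

We keep the notation of the preceding section. Let $\kappa$ be an algebraically closed field containing $\F_q$. The group $G_h$ acts on $U = \F_q y_1 \oplus \cdots \oplus \F_q y_h$, and hence on the rational function field $\kappa(y_1, \ldots, y_h)$. We denote by $L_h$ the subfield of homogeneous elements of degree zero, which is the function field of ${\mathbb P}^{h-1}_\kappa$.

\begin{thm}\label{projective}
For all $h \ge j$ one has $\delta(L_h|\kappa) \ge h+1-j$.
\end{thm}

\Pf Let $M$ be an accessory extension of the $G_h$-field $L_h$, and let $\kappa \subseteq E \subseteq M$ be a stable subfield with non-trivial action. If $h=j$, it is enough to note that $E \neq \kappa$, so that $E$ is transcendental over $\kappa$. Suppose now that $h>j$ and that the assertion holds for $h-1$.

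\vskip8pt

Let $D \subseteq G_h$ be the stabilizer of the vector $y_h$. Its action on $U/\F_q y_h$ gives an exact sequence
\[ 1 \longrightarrow N \longrightarrow D \longrightarrow G_{h-1} \longrightarrow 1 \;, \]
where $N \simeq \F_q^{h-1}$ consists of the substitutions $y_i \mapsto y_i + a_i y_h$ for $i<h$. As a module for $G_{h-1}$, the group $N$ is the dual of the standard representation. Since $h-1 \ge 2$, we have $[D,N]=N$. Since $h-1 \ge j$, the group $G_{h-1}$ is perfect, and it follows that $D$ is admissible.

\vskip8pt

Let $v$ be the valuation of $L_h$ given by the order of vanishing along the hyperplane $y_h=0$. It is trivial on $\kappa$ and $D$-invariant. Its residue field is $L_{h-1}$, on which $D$ acts through $G_{h-1}$. Choose an extension $w$ of $v$ to $M$, and apply \ref{key} to $D$. We find that $w$ is $D$-invariant, that $N$ acts trivially on $\ol{M}$, and that $\ol{M}$ is an accessory extension of the $G_{h-1}$-field $L_{h-1}$.

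\vskip8pt

The kernel of the action of $G_h$ on $E$ consists of scalar matrices, and $D$ contains no such matrix except the identity. So $D$ acts faithfully on $E$. This has two consequences. First, $N$ acts non-trivially on $E$ but trivially on $\ol{E}$, and hence $w$ is non-trivial on $E$. By (V1),
\[ \trdeg(E|\kappa) \ge \trdeg(\ol{E}|\kappa) + 1 \;. \]
Secondly, $D$ is not solvable, so (V3) shows that $G_{h-1} = D/N$ acts non-trivially on $\ol{E}$. Therefore $\trdeg(\ol{E}|\kappa) \ge \delta(L_{h-1}|\kappa) \ge h-j$, and the assertion follows. \qed

\begin{cor}\label{additive}
Let $q \ge 4$ and $h \ge 2$. Let $L$ be the splitting field of the general additive polynomial
\[ T^{q^h} + a_1 T^{q^{h-1}} + \cdots + a_{h-1}T^q + a_h T \]
over $K = \kappa(a_1, \ldots, a_h)$. Then the minimum of $\ed_\kappa(LK'|K')$, taken over all finite solvable Galois extensions $K'|K$, is $h-1$.
\end{cor}

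\Pf We take $j=2$. By Dickson's theorem \cite{Dickson}, we have $L = \kappa(y_1, \ldots, y_h)$, the set of roots is $U$, and $\Gal(L|K) = \GL_h(\F_q)$. The order of vanishing at the origin is a $G_h$-invariant valuation of $L$ with residue field $L_h$. So the lower bound follows from \ref{basechange} (ii), \ref{properties} (ii) and \ref{projective}.

\vskip8pt

For the upper bound let $K' = K(c)$ with $c^{q^h-1} = a_h$. The elements of $c^{-1}U$ are the roots of a polynomial $T^{q^h} + b_1T^{q^{h-1}} + \cdots + b_{h-1}T^q + T$ with $b_i \in K'$. The field which they generate over $\kappa$ carries a faithful action of $\Gal(LK'|K')$, and it is algebraic over $\kappa(b_1, \ldots, b_{h-1})$. \qed

\subsection{The Lubin-Tate space of level one}\label{sec:LT}

From now on $q=p$. Put $W = W(\Fpb)$ and $k_0 = W[\frac{1}{p}]$, and let $k$ be an algebraic closure of $k_0$. Fix a one-dimensional formal group of height $h \ge j$ over $\Fpb$. Let $R_0$ be its deformation ring, let $H$ be the universal deformation, and let $R_1$ be the ring which classifies deformations together with a Drinfeld basis of the $p$-torsion. Write $\fm$ for the maximal ideal of $R_1$. The universal Drinfeld basis is a map $\lambda: \F_p^h \to \fm$ which is a homomorphism for the group law of $H$. The group $\GL_h(\F_p)$ acts on the $R_0$-algebra $R_1$ in such a way that $g(\lambda(e)) = \lambda(ge)$. We need the following facts from \cite[4.2, 4.3]{Drinfeld} and \cite[2.1.2]{Strauch1}.

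\begin{thm}\label{drinfeld}
{\rm (i)} There is an isomorphism $R_0 \simeq W[[u_1, \ldots, u_{h-1}]]$.

\vskip5pt

{\rm (ii)} The ring $R_1$ is regular local, and it is finite and flat over $R_0$. The images under $\lambda$ of a basis of $\F_p^h$ form a regular system of parameters.

\vskip5pt

{\rm (iii)} The scheme $\Spec R_1[\frac{1}{p}]$ is the $\GL_h(\F_p)$-torsor of bases of $H[p]$ over $\Spec R_0[\frac{1}{p}]$. \qed
\end{thm}

\begin{para}\label{Omega}{\it The field $\Omega$.}
By \ref{drinfeld}, the extension $\Frac(R_1)|\Frac(R_0)$ is Galois with group $\GL_h(\F_p)$. Let $\Omega$ be a compositum of $\Frac(R_1)$ and $k$ over $k_0$. The group $\Gal(k|k_0)$ is prosolvable, because $k_0$ is a complete discretely valued field with algebraically closed residue field. We can thus apply \ref{basechange} (i) to $K' = k \cdot \Frac(R_0)$. It shows that $G_h$ acts on $\Omega$ by $k$-automorphisms, and that $\Omega$ is accessory over $\Frac(R_1)$.
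\end{para}

\begin{prop}\label{LT}
One has $\delta(\Omega|k) \ge h+1-j$.
\end{prop}

\Pf As $k|k_0$ is algebraic and $\Omega$ is accessory over $\Frac(R_1)$, we have
\[ \delta(\Omega|k) \ge \delta(\Omega|k_0) \ge \delta(\Frac(R_1)|k_0) \;. \]
Let $y_1, \ldots, y_h \in \fm/\fm^2$ be the classes of the images of the standard basis under $\lambda$. By \ref{drinfeld} (ii), the graded ring $\bigoplus_i \fm^i/\fm^{i+1}$ is the polynomial ring $\Fpb[y_1, \ldots, y_h]$. Modulo $\fm^2$ the group law of $H$ is ordinary addition. Hence $\lambda$ induces an equivariant $\F_p$-linear isomorphism of $\F_p^h$ onto $\F_p y_1 \oplus \cdots \oplus \F_p y_h$, and $G_h$ acts on the graded ring as in section \ref{sec:proj}.

\vskip8pt

The $\fm$-adic order is therefore a $G_h$-invariant valuation of $\Frac(R_1)$ whose residue field is the $G_h$-field $L_h$, for $\kappa = \Fpb$. On $k_0$ it induces the $p$-adic valuation, so $\ol{k_0} = \Fpb$. By \ref{properties} (ii) and \ref{projective},
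\[ \delta(\Frac(R_1)|k_0) \ge \delta(L_h|\Fpb) \ge h+1-j \;. \]
This proves the proposition. \qed

\section{Can radicals compress a congruence cover?}

We now transfer the bound \ref{LT} to modular varieties, by exhibiting an equivariant $\Omega$-valued point on them. As before, $q=p$ and $G = G_h = \SL_h(\F_p)$.

\subsection{Ball quotients}

We use the notation of the introduction. Thus $p$ is good and split, and $h = n+1 \ge j$. By strong approximation for $\SU(V)$, the map $\Gamma_{m'} \to G$ is surjective for every $m'$ prime to $p$. The group $G$ acts on $\C(Y)$ with fixed field $\C(X)$, and the kernel of this action consists of scalars. In \ref{moduli} and \ref{basicpoint} we assume that $\Gamma = \Gamma_m$ with $m \ge 3$. Then $X$ and $Y$ are smooth, and $G$ acts freely on $Y$.

\begin{para}\label{moduli}{\it The moduli interpretation.}
Choose $\xi \in \cO_F$ prime to $p$ with $\ol{\xi} = -\xi$. The alternating form $\psi = {\rm Tr}_{F|\Q}(\xi \langle \cdot, \cdot \rangle)$ is integral on $\Lambda$ and perfect on $\Lambda \otimes \Z_p$. For each $z \in \B^n$ there is a unique $F$-linear complex structure on $V \otimes_\Q \R$ for which $\psi$ is a Riemann form, and which is given by scalars on $z$, on $z^\perp$, and at each definite place. We obtain an abelian variety $A_z = (V \otimes_\Q \R)/\Lambda$ with an action of $\cO_F$, a polarization of degree prime to $p$, and a level-$m$ structure. Let $r_\tau$ be the multiplicity of an embedding $\tau: F \to \C$ in $\Lie A_z$. Then $r_\tau + r_{\ol{\tau}} = h$. At the indefinite place there is an embedding $\tau_0$ with $r_{\tau_0} = 1$, and at all other places $r_\tau \in \{0,h\}$.

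\vskip8pt

The fields $\C$ and $k$ are algebraically closed of characteristic zero and have the cardinality of the continuum. We identify them by an isomorphism under which $\tau_0$ becomes the embedding $F \to F_\fp = \Q_p \subseteq k$. Since $p$ splits completely, all embeddings $\tau$ now have image in $\Q_p$, and they correspond bijectively to the primes $\fq$ of $F$ above $p$.

\vskip8pt

Abelian schemes with the structures above, subject to the determinant condition given by the numbers $r_\tau$, are classified by a quasi-projective scheme $\cM$ over $W$, and $X$ is a connected component of $\cM_k$, cf. \cite[sections 5 and 8]{Kottwitz}. Here we use that a unitary automorphism of $\Lambda$ which is congruent to $1$ modulo $m$ lies in $\Gamma_m$, its determinant being a root of unity congruent to $1$ modulo $m$. Let $A$ be the universal abelian scheme over $\cM$. We have $A[p^\infty] = \prod_{\fq|p} A[\fq^\infty]$, where $A[\fq^\infty]$ has height $h$ and dimension $r_\tau$ if $\fq$ corresponds to $\tau$.
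\end{para}

\begin{lemma}\label{basicpoint}
There is a $W$-morphism $f: \Spec R_0 \to \cM$ such that $f^*A[\fp^\infty] \simeq H[p^\infty]$, and such that $f$ maps $\Spec(R_0 \otimes_W k)$ into $X$.
\end{lemma}

\Pf We begin by constructing a CM point of $X$. Let $F^+$ be the maximal totally real subfield of $F$. The self-adjoint elements of $\End_F(V)$ form an $F^+$-vector space, and its completion at the prime below $\fp$ is $\End_{F_\fp}(V \otimes_F F_\fp)$. By weak approximation there is a self-adjoint element $a$ with the following two properties, each of which defines a non-empty open set in the respective completion:

\vskip5pt

(a) at the indefinite place, $a$ has $h$ distinct real eigenvalues;

(b) the characteristic polynomial of $a$ is irreducible over $F_\fp$.

\vskip5pt

By (a), the eigenlines of $a$ at the indefinite place are mutually orthogonal, so exactly one of them is negative. Call it $z$. Then $a$ commutes with the complex structure attached to $z$. By (b), the algebra $F' = F[a]$ is a field of degree $h$ over $F$, and $F'_\fp = F' \otimes_F F_\fp$ is a field of degree $h$ over $\Q_p$. As $[F':\Q] = 2 \dim A_z$, the abelian variety $A_z$ has complex multiplication. It is therefore defined over a number field and has potentially good reduction \cite{ST}. The point of $X(k)$ given by $z$ thus extends to a point of $\cM(\cO_{k_1})$, for some finite extension $k_1$ of $k_0$. Let $x \in \cM(\Fpb)$ be its reduction.

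\vskip8pt

The $p$-divisible group $A_x[\fp^\infty]$ has height $h$ and dimension one. The rational Tate module of its \'etale part has dimension less than $h$ over $\Q_p$, and it is a vector space over $F'_\fp$. Hence it is zero, and $A_x[\fp^\infty]$ comes from a one-dimensional formal group of height $h$. Over $\Fpb$ such a formal group is unique up to isomorphism, so it is the one of section \ref{sec:LT}.

\vskip8pt

By the Serre-Tate theorem \cite[1.2.1]{Katz}, to deform $x$ is to deform $A_x[p^\infty]$ with its $\cO_F$-action and polarization. The polarization identifies $A_x[\ol{\fq}^\infty]$ with the dual of $A_x[\fq^\infty]$. So a deformation of $x$ amounts to a deformation of one member of each such pair. For each pair other than $\{\fp, \ol{\fp}\}$ one member is \'etale and deforms uniquely. The completed local ring of $\cM$ at $x$ is therefore $R_0$, and over it $A[\fp^\infty]$ is the universal deformation. This gives $f$.

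\vskip8pt

The ring $R_0 \otimes_W k$ is the union of the rings $\cO_{k'}[[u_1, \ldots, u_{h-1}]][\frac{1}{p}]$ for finite extensions $k'|k_0$, and hence is an integral domain. Its spectrum thus maps into a single connected component of $\cM_k$. The $\cO_{k_1}$-valued point above factors through $f$, so this component is $X$. \qed

\begin{prop}\label{ball}
For every group $\Gamma$ as in the introduction one has $\delta(\C(Y)|\C) \ge h+1-j$.
\end{prop}

\Pf Replacing $\Gamma$ by $\Gamma_{m'}$, where $m' \ge 3$ is a multiple of $m$ prime to $p$, replaces the $G$-field $\C(Y)$ by an extension. By \ref{properties} (i) we may thus assume that we are in the situation of \ref{moduli}.

\vskip8pt

Let $\widehat{Y} \to X$ be the $\GL_h(\F_p)$-torsor of bases of $A[\fp]$. Its monodromy group is $G$. Its connected components are therefore $G$-stable, and each is isomorphic to $Y$, up to twisting the action by an automorphism of $G$. Such a twist does not affect $\delta$. By \ref{basicpoint} and \ref{drinfeld} (iii), the pull-back of $\widehat{Y}$ to $\Spec(R_0 \otimes_W k)$ is $\Spec(R_1 \otimes_W k)$. The multiplication map $R_1 \otimes_W k \to \Omega$ is $G$-equivariant by \ref{Omega}. We obtain a $G$-equivariant $k$-morphism from $\Spec \Omega$ to a component of $\widehat{Y}$, and the assertion follows from \ref{points} and \ref{LT}. \qed

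\vskip8pt

{\it Proof of \ref{result2} {\rm (i)} and of \ref{result1}.} By \ref{basechange} (ii) and \ref{ball},
\[ \ed_\C(LK'|K') \ge \delta(L|\C) \ge h+1-j = n+2-j \;. \]
If $p \ge 5$ and $K'|K$ is solvable, we can take $j=2$. The lower bound is then $n$, which is the transcendence degree of $LK'$ over $\C$. \qed

\begin{rems}
(i) Some restriction on $p$ is needed in \ref{result1}. For $n=2$ and $p=2$ the group $G$ is the simple group of order $168$. Klein showed that every extension with this group is pulled back from his quartic curve after a solvable base change, cf. \cite{FKW2}.

\vskip5pt

(ii) One cannot allow radicals together with arbitrary extensions of degree prime to $p$. The fixed field in $L$ of a Borel subgroup of $G$ has degree prime to $p$ over $K$, and $L$ is solvable over it.
\end{rems}

\subsection{Application to Siegel modular varieties}

The following statement, together with \ref{basechange} (ii), proves \ref{result2} (ii).

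\begin{prop}
Let $g \ge j$, and embed $G_g = \SL_g(\F_p)$ into $\Sp_{2g}(\F_p)$ by letting it act on a pair of complementary Lagrangian subspaces. Then $G_g$ acts non-trivially on $\C(\cA_{g,p})$, and $\delta(\C(\cA_{g,p})|\C) \ge g+1-j$.
\end{prop}

\Pf The first assertion holds because the kernel of the action of $\Sp_{2g}(\F_p)$ on $\cA_{g,p}$ is $\{\pm 1\}$.

\vskip8pt

Choose an integer $m \ge 3$ prime to $p$, and an imaginary quadratic field $F$, of discriminant $d$, in which $p = \fp \ol{\fp}$ splits. Equip $\Lambda = \cO_F^g$ with the hermitian form ${\rm diag}(1, \ldots, 1, -1)$. The alternating form ${\rm Tr}_{F|\Q}(\langle \cdot, \cdot \rangle/\sqrt{d})$ is unimodular on $\Lambda$. It gives an embedding $\Gamma_1 \subseteq \Sp_{2g}(\Z)$ and a principal polarization on each $A_z$. The summands $\Lambda/\fp\Lambda$ and $\Lambda/\ol{\fp}\Lambda$ of $\Lambda/p\Lambda$ are complementary Lagrangian subspaces, and thus dual to each other. For $\Gamma = \Gamma_m$ we therefore have $\Gamma(\fp) = \Gamma_{mp}$, and the family $A_z$ defines a morphism of varieties
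\[ Y = \Gamma_{mp} \backslash \B^{g-1} \longrightarrow \cA_{g,mp} \;. \]
It is equivariant for an embedding $G_g \subseteq \Sp_{2g}(\F_p)$ as in the statement, and all such embeddings have conjugate images. The variety $\cA_{g,mp}$ is smooth and connected, and $\Sp_{2g}(\F_p)$ acts freely on it since $m \ge 3$. Applying \ref{properties} (i), then \ref{points} to the generic point of $Y$, and finally \ref{ball}, we obtain
\[ \delta(\C(\cA_{g,p})|\C) \ge \delta(\C(\cA_{g,mp})|\C) \ge \delta(\C(Y)|\C) \ge g+1-j \;. \]
This completes the proof. \qed

\end{document}
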